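\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}

\title{The optimal slowdown of interactive coding\\ over noisy networks of a given degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study synchronous computations over a network whose links suffer from random noise. Rajagopalan and Schulman (1994) showed that on a network of maximal degree~$\Delta$, any computation can be protected at the price of an $O(\log\Delta)$ slowdown. The best known lower bound, due to Braverman, Efremenko, Gelles and Haeupler (2016), is $\Omega(\log\Delta/\log\log\Delta)$.

We close this gap and prove that the Rajagopalan--Schulman bound is optimal. For links that erase each transmission with probability~$\eps$ we also find the leading constant: the worst-case slowdown is $(1+o(1))\log\Delta/\log(1/\eps)$. It is attained by a deterministic scheme that runs a challenge-response handshake on every link, and it cannot be improved even with shared randomness and unbounded computation. In addition, we determine up to a constant factor the slowdown of every tree network with erasures.
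\end{abstract}

\section{Introduction}

Consider $n$ parties that sit at the vertices of a graph and perform a computation by sending, in every round, one bit to each of their neighbors. If the links are noisy, the parties must use a coding scheme, and the computation takes longer. The factor by which long computations are stretched by the best possible scheme is the \emph{slowdown} of the network.

For two parties, Schulman~\cite{Sch96} showed that the slowdown is a constant. Rajagopalan and Schulman~\cite{RS94} extended this to all networks, with a slowdown of $O(\log(\Delta+1))$, where $\Delta$ is the maximal degree. Their work left open whether this dependence on the degree is necessary. More than twenty years later, Braverman, Efremenko, Gelles and Haeupler~\cite{BEGH18} proved that the star with $\Delta$ leaves has slowdown $\Theta(\log\Delta/\log\log\Delta)$. So some dependence is needed, but the star cannot show that the bound of~\cite{RS94} is tight. It remained possible that a $\log\log\Delta$ factor can be saved on every network.

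In this work we approach the question through \emph{erasure} noise. An erasure never misleads the receiver, so the parties can simply wait until it is over. Gelles and Iyer~\cite{GI18} turned this into a two-party scheme in which one party sends a challenge, the other responds, and a single parity bit keeps them in step however long the noise lasts. In a network, such waiting is contagious, because a party that waits for one neighbor keeps all its other neighbors waiting. One may hope that coding, forwarding or speculation would do better.

Our main result is that in the worst case they do not, not even in the leading constant.

\begin{theorem}[main, informal]\label{thm:main}
Fix an erasure probability $\eps\in(0,1)$ and a channel alphabet of size at least~$2$. The largest slowdown of a network of maximal degree~$\Delta$ is
\[
(1+o(1))\,\frac{\log\Delta}{\log(1/\eps)}\qquad\text{as }\Delta\to\infty .
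\]
The upper bound is achieved by an efficient deterministic scheme. The lower bound holds for all schemes.
\end{theorem}

Bit flips are at least as harmful as erasures, so this settles the question in its original setting.

\begin{corollary}\label{cor:bsc}
Over a binary symmetric channel with any fixed crossover probability $p\in(0,1/2)$, the largest slowdown of a network of maximal degree~$\Delta$ is $\Theta(\log\Delta)$.
\end{corollary}

Our second result concerns individual networks. Let $\beta_G(k)$ be the largest number of vertices in a ball of radius~$k$ in~$G$, and define
\[
\kappa(G)=\min_{k\in\{1,2,\dots\}}\ \frac{2^k+\log\beta_G(k)}{k}.
\]

\begin{theorem}[trees, informal]\label{thm:main2}
Over any fixed erasure channel, the slowdown of every tree~$G$ is $\Theta(\kappa(G))$.
\end{theorem}

For the complete $(\Delta-1)$-ary tree of depth~$h$ this gives
\[
\Theta\Bigl(\log\Delta\cdot\min\Bigl\{1,\frac{h}{\log\log\Delta}\Bigr\}\Bigr).
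\]
Depth~$1$ recovers the bound of~\cite{BEGH18} for the star, and depth $\log\log\Delta$ already forces the full $\Omega(\log\Delta)$.

These results determine the slowdown in terms of the degree. In terms of $n$ alone, Theorem~\ref{thm:main2} shows that the worst tree has slowdown $\Theta(\log n/\log\log n)$ under erasures. We do not decide whether some other network on $n$ vertices needs $\Omega(\log n)$.

\subparagraph{Organization.}
The rest of this section outlines the proofs and discusses earlier work. Section~\ref{sec:model} defines the model. Section~\ref{sec:scheme} gives the coding scheme of Theorem~\ref{thm:main}, and Section~\ref{sec:lower} proves the matching lower bound and Corollary~\ref{cor:bsc}. Theorem~\ref{thm:main2} is proved in Section~\ref{sec:trees}.

\subsection{Overview of the Techniques}

Suppose every link runs a handshake, and a party moves to the next round once it has heard from all its neighbors. Any delay can then be traced back along a chain of adjacent links, each waiting for the one before it. For $h$ rounds there are roughly $\Delta^h$ such chains. The unluckiest of them meets about $h\log\Delta/\log(1/\eps)$ erasures, and this is the running time.

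The lower bound shows that the same chains delay every scheme. In a graph that locally looks like a tree, there is likely to be a path of length~$h$ whose links are erased one after the other, each for about $\log\Delta/\log(1/\eps)$ timesteps. Throughout this period, the view of the party at the end of the path does not depend on the input of the party at its beginning.

This does not yet bound the slowdown, since the information could have been sent long in advance. We therefore use a pointer-chasing task in which the next relevant input bit of each party is selected by a \emph{key}, which consists of parities of the current bits of distant parties. A party that cannot guess its key wastes almost everything it sends in advance. The key must have at least about $\log\log\Delta$ bits for this to work. In a star, delivering those bits takes $\log\log\Delta$ rounds and only one burst of erasures is gained in return. With long paths this cost is shared by $h$ bursts, and it becomes negligible.

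Information that was sent in advance may still accumulate over a long computation. We control it with a single potential, the total entropy deficiency of the parts of the inputs that remain relevant.

\paragraph*{Trees.}
On a tree, a party can tell its neighbor how it would answer every possible continuation for the next $k$ rounds. This takes about $2^k$ bits and removes the chains that turn back on themselves within those rounds. The number of remaining chains is governed by $\beta_G(k)$. The lower-bound argument shows that the best choice of~$k$ is optimal up to a constant.

\subsection{Related Work}

Interactive coding began with Schulman~\cite{Sch96}; see~\cite{Gel17} for a survey. The network scheme of~\cite{RS94} was made efficient in~\cite{GMS14}. Alon et al.~\cite{ABEGH19} obtained a constant slowdown on highly connected networks, so a large degree alone does not force a large slowdown. Gelles and Kalai~\cite{GK19} proved an $\Omega(\log n)$ communication blowup for the cycle in a different model, where parties may stay silent and only the transmitted bits are counted. In our model the cycle has constant slowdown.

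Our schemes are assembled from known ideas. The parity handshake is that of Gelles and Iyer~\cite{GI18}, who build on~\cite{EGH16,DHMSY18}; it is a relative of the alternating bit protocol~\cite{BSW69}. Its binary replacement is adapted from Gupta and Zhang~\cite{GZ22}. Waiting for all neighbors is the synchronizer of Awerbuch~\cite{Awe85}, whose behavior under random delays was studied in~\cite{RSi94}. Union bounds over chains of delays appear in~\cite{RS94} and in the work of Censor-Hillel et al.~\cite{CHHZ19} on radio networks. The latter also proves $\Omega(\log\Delta)$ lower bounds in the radio model, for restricted classes of schemes.

Closest to our work is~\cite{BEGH18}. From it we take the idea of combining pointer chasing (cf.~\cite{NW93}) with parities that are hidden by bursts of erasures, and the idea of sending look-ahead tables, which they use on the star. The main new ingredients here are bursts that follow one another along a path, and a potential argument that works on any network and loses only a $1-o(1)$ factor.

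\section{Model Definition}\label{sec:model}

\subparagraph*{Standard notations.}
We write $[k]=\{1,\dots,k\}$ and use $\circ$ for concatenation. Logarithms are binary and $H$ denotes Shannon entropy. The erasure probability $\eps\in(0,1)$ and the alphabet size $q\ge2$ are fixed, and $\lambda=\log(1/\eps)$. Hidden constants may depend on $\eps$ and~$q$.

\subparagraph*{Interactive computation.}
A network is a finite connected graph $G=(V,E)$ with $n\ge2$ vertices, known to all parties. Each party holds a private input. A noiseless protocol~$\pi$ of length~$T$ has $T$ rounds. In each round, every party sends one bit to each neighbor. These bits may differ between neighbors, and they are functions of the sender's input and of its \emph{transcript}, that is, the bits it received in earlier rounds.

\subparagraph*{Erasures.}
In each \emph{timestep} of the noisy network, every party sends to each neighbor one symbol from an alphabet of size~$q$. Each transmission is independently replaced by~$\bot$ with probability~$\eps$. The sender is not told whether this happened.

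\subparagraph*{Coding schemes and slowdown.}
A coding scheme for~$\pi$ is a protocol of fixed length over the noisy network. It may use shared and private randomness and unbounded computation. It \emph{succeeds} if every party outputs its transcript in~$\pi$. Let $R(\pi)$ be the least length of a scheme that succeeds with probability at least~$1/2$ on every input. The slowdown of~$G$ is
\[
\sigma(G)=\limsup_{T\to\infty}\ \sup_{\pi\text{ of length }T}\frac{R(\pi)}{T}.
\]
The network is fixed while $T$ grows, so additive terms such as $\log n$ do not contribute to~$\sigma(G)$.

\section{A coding scheme for any network}\label{sec:scheme}

Fix $\delta\in(0,1)$. We first use an alphabet of size~$4$, and pass to a binary alphabet in Section~\ref{sec:binary}.

\subsection{The Coding Scheme}

Consider one link and call its endpoints Alice and Bob. Alice has bits $a_1,a_2,\dots$ and Bob has bits $b_1,b_2,\dots$, which become available to them in order, at arbitrary times. \emph{Exchange~$t$} is the task of trading $a_t$ for~$b_t$. Exchange~$0$ is complete from the start.

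\begin{definition}\label{def:hs}
A \emph{handshake} is a protocol on the link that works in \emph{slots} of $\ell=\ell(\eps,\delta)$ timesteps. Each slot is good or bad, depending only on the erasures on this link during this slot, and the following hold.
\begin{enumerate}
\item The bits that a party accepts form a prefix of the other party's sequence. When exchange~$t$ is complete, each party has accepted at least $t$ bits.
\item If at the end of a slot exchange $t-1$ is complete and $a_t,b_t$ are available, then exchange~$t$ is complete after at most four more good slots.
\item A slot is bad with probability at most $\frac12\eps^{(1-\delta)\ell}$.
\end{enumerate}
\end{definition}

The following protocol is the scheme of~\cite{GI18}, modified so that a party can also wait for its own next bit.

\subparagraph*{The parity handshake.}
Alice and Bob hold counters $r_A=r_B=0$. Each also holds a current message, initially $(0,0)$, which it sends $\ell$ times in every slot. A message is received if at least one copy arrives.
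\begin{description}
\item[Alice.] At the start of a slot, if $a_{r_A+1}$ is available, she sets her message to $(a_{r_A+1},\,(r_A+1)\bmod2)$. At the end of the slot, if she received $(x,\rho)$ with $\rho\not\equiv r_A\pmod 2$, she accepts~$x$ and increases~$r_A$ by one.
\item[Bob.] At the start of a slot, if $r_B\ge1$ and $b_{r_B}$ is available, he sets his message to $(b_{r_B},\,r_B\bmod2)$. At the end of the slot, if he received $(x,\rho)$ with $\rho\not\equiv r_B\pmod 2$, he accepts~$x$ and increases~$r_B$ by one.
\end{description}
Exchange~$t$ is complete when $r_A\ge t$. A slot is good if both messages are received.

\subparagraph*{The network scheme.}
Every link runs a handshake, with the roles assigned arbitrarily. Its $t$-th exchange carries the two bits that $\pi$ sends over the link in round~$t$. A party makes its bits for round~$t$ available as soon as it has accepted $t-1$ bits on each of its links.

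\subsection{Analysis}

\begin{lemma}\label{lem:parity}
For a large enough $\ell$, the parity handshake satisfies Definition~\ref{def:hs}.
\end{lemma}
\begin{proof}
Let $s_A$ and $s_B$ be the indices of the bits in the current messages, initially~$0$. We claim that at all times
\[
r_A\le s_B\le r_B\le s_A\le r_A+1 .
\]
Given these inequalities, Bob accepts a received message exactly when $s_A=r_B+1$, and Alice does so exactly when $s_B=r_A+1$. Hence every update has one of the forms $s_A\gets r_A+1$, $r_B\gets s_A$, $s_B\gets r_B$, $r_A\gets s_B$, and each of these preserves the inequalities. This proves the claim and Item~1.

In the situation of Item~2, we have $s_A\ge t$ from the next slot on. After one good slot $r_B\ge t$, and from the following slot on $s_B\ge t$. After a second good slot $r_A\ge t$. Finally, a slot is bad with probability at most $2\eps^\ell$, which gives Item~3 for large~$\ell$.
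\end{proof}

We bound the running time in a form that will also serve for trees. Suppose that every handshake has finitely many exchanges, and that every exchange has a set of \emph{predecessors}. We require that the predecessor relation is acyclic, that it includes the previous exchange of the same handshake, and that both bits of an exchange are available once its predecessors are complete. A \emph{chain} is a sequence of exchanges, each a predecessor of the next, that starts at an exchange without predecessors and ends at the last exchange of some handshake.

\begin{lemma}\label{lem:chain}
There is a constant $C=C(\eps,\delta)$ for which the following holds. Suppose there are at most $P$ chains, each with at most $m$ exchanges, and let $R$ be a multiple of~$\ell$. Then all exchanges are complete after $R$ timesteps, except with probability at most $P\,C^m\eps^{(1-\delta)R}$.
\end{lemma}
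\begin{proof}
Define the \emph{duration} of a chain as follows. Starting at time zero, wait for four good slots on the link of its first exchange, then for four more on the link of its second exchange, and so on.

Start from the last exchange of a handshake and repeatedly step to the predecessor that completes last. This produces a chain. By Item~2 and induction along the chain, the handshake finishes within the duration of this chain.

Now fix a chain, and put $S=R/\ell$ and $\theta=\eps^{(1-\delta)\ell}$. In each slot the waiting process looks at one link, which is determined by the earlier slots. So the slots it sees are independent, and each is bad with probability at most $\theta/2$. If the duration exceeds $S$ slots, then at least $S-4m$ of the first $S$ are bad. This has probability at most
\[
2^S(\theta/2)^{S-4m}=\theta^S(2/\theta)^{4m},
\]
where the bound is trivial if $S<4m$. Take $C=(2/\theta)^4$ and sum over the chains.
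\end{proof}

\begin{theorem}\label{thm:upper}
Let $G$ have maximal degree~$\Delta$ and let $\pi$ have length~$T$. The network scheme succeeds within
\[
\frac{\log(4C\Delta)}{(1-\delta)\lambda}\,T+\ell
\]
timesteps, except with probability at most $|E|\,2^{-T}$.
\end{theorem}
\begin{proof}
By Item~1 and induction on time, every accepted bit agrees with~$\pi$. For $t\ge2$, let the predecessors of exchange~$t$ on a link~$e$ be the exchanges $t-1$ on $e$ and on the links that share an endpoint with~$e$. There are at most $|E|(2\Delta)^T$ chains, each with $T$ exchanges. Apply Lemma~\ref{lem:chain}.
\end{proof}

Apart from evaluating $\pi$, a party only updates a few registers per link in each timestep, so the scheme is efficient.

\subsection{Reducing the alphabet size}\label{sec:binary}

Encoding the four messages by a fixed binary code would lose a constant factor. We avoid the loss by using the speaker, listener and passer modes of Gupta and Zhang~\cite{GZ22}, adapted to simultaneous transmissions and to bits that are not yet available.

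\begin{lemma}\label{lem:binary}
There is a handshake over the binary alphabet. Consequently, Lemma~\ref{lem:chain} and Theorem~\ref{thm:upper} hold for every $q\ge2$.
\end{lemma}
\begin{proof}
Let $\ell=s^2$. A slot consists of $s$ \emph{steps}, and in each step each party sends one bit, repeated $s$ times. Modes change only at the end of a slot, and all the rules below refer to the current slot. Initially Alice is a speaker and Bob is a listener. Each party has a flag, initially lowered, which it keeps from one slot to the next.
\begin{description}
\item[Speaker.] Send~$1$ until a~$1$ is received. From the next step on, send the pending bit, provided it was available at the start of the slot; otherwise keep sending~$1$. If the pending bit is sent in some step and a~$1$ is received in the next step, become a passer.
\item[Listener.] Send~$1$ if something was received in the previous step, and send~$0$ otherwise. If the first bit received is~$1$ and a later one is~$0$, raise the flag. If the first bit received is~$0$, accept~$0$ if the flag is raised and~$1$ if it is not; then lower the flag and become a speaker.
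\item[Passer.] Send~$0$. If a~$1$ is received, become a listener.
\end{description}
Say that step $j<s$ is \emph{confirmed} for a party if its bit in step~$j$ and the other party's bit in step $j+1$ both arrive. A slot is good if each party has at least three confirmed steps. For a given party these $s-1$ events are independent. So a slot is bad with probability at most $2\cdot2^s(2\eps^s)^{s-3}=2^{O(s)}\eps^{\ell}$, which gives Item~3 for large~$s$.

Suppose the modes are (speaker, listener). The speaker sends its pending bit only after the listener has received something in this slot, so the first bit the listener receives is~$1$. The flag can be raised only if the pending bit is~$0$, and in that case it has been raised by the time the speaker becomes a passer. If the bit is available and the speaker has confirmed steps $j_1<j_2<j_3$, then it sends the pending bit in step $j_3\ge j_1+2$ and becomes a passer.

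In the modes (passer, listener), the listener accepts the correct bit and becomes a speaker if it receives anything. The passer can receive a~$1$ only in that case. So the modes either stay as they are, or become (passer, speaker) or (listener, speaker). In the modes (passer, speaker), the speaker receives no~$1$, so it sends only ones and remains a speaker. From both of these pairs, one good slot leads to (listener, speaker).

Thus two good slots suffice to deliver an available bit and swap the roles, and no slot undoes progress. Declare exchange~$t$ complete when the initial modes return for the $t$-th time. Items~1 and~2 follow.
\end{proof}

\section{A matching lower bound}\label{sec:lower}

\subsection{The Task}

A \emph{layout} on~$G$ consists of a nonempty set $I\subseteq V$ of \emph{players}, an integer~$L$, and, for every $i\in I$, pairwise disjoint \emph{groups} $S_{i,1},\dots,S_{i,L}\subseteq I$. Let $\Gamma=\{0,1\}^L$.

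The \emph{pointer task} of depth~$m$ is defined as follows. Player~$i$ holds a function $X_i$ that assigns a bit to every string over~$\Gamma$ of length less than~$m$. We view these strings as the nodes of a tree. The other parties have no input. Player~$i$ starts with the empty pointer~$p_i^0$. At level $t=0,\dots,m-1$, its \emph{label}, \emph{key} and next pointer are
\[
y_i^t=X_i(p_i^t),\qquad
z_i^t=\Bigl(\bigoplus_{w\in S_{i,j}}y_w^t\Bigr)_{j\in[L]},\qquad
p_i^{t+1}=p_i^t\circ z_i^t .
\]
Every player~$i$ must output $p_i^m$.

Fix the erasures in a \emph{window} of $W$ timesteps. We say that $w$ \emph{reaches}~$i$ if $w=i$, or if there is a walk from $w$ to~$i$ along unerased transmissions at strictly increasing times in the window. By induction on time, the symbols that $i$ sends and receives in the window are determined by the states, at the start of the window, of the parties that reach~$i$.

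\begin{definition}\label{def:shield}
Let $W,M\ge1$ be integers. A layout is \emph{$(W,M,\gamma)$-shielded} if for every $i\in I$ and every $B\subseteq I$ with $|B|\le M$,
\[
\E\bigl[(3/4)^{Y}\bigr]\le\gamma .
\]
Here $Y$ is the number of groups $S_{i,j}$ that contain a player outside~$B$ who does not reach~$i$, and the expectation is over the erasures in a window of $W$ timesteps.
\end{definition}

We also put $c=2W\log q\cdot\sum_{i\in I}\deg(i)$. This bounds the number of bits that the players send and receive in a window whose erasures are fixed.

\subsection{Analysis}

\subparagraph*{Preliminaries.}
Fix a $(W,M,\gamma)$-shielded layout and a deterministic scheme whose length is $A$ windows. Let the inputs be independent and uniform.

We follow an observer who uncovers the execution and the labels in $m$ moves. The observer is only a device for the analysis and tells the parties nothing. Its \emph{record} $\cH_t$ before move~$t$ contains the labels of all players at the levels below~$t$, together with all the erasures and all the symbols sent in some initial sequence of windows. The record $\cH_0$ is empty. Note that $\cH_t$ determines all the pointers~$p_i^t$. There are two kinds of moves, and the choice between them will depend only on~$\cH_t$.
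\begin{itemize}
\item A \emph{window move} uncovers the next window and all the labels at level~$t$.
\item A \emph{free move} uncovers only the labels at level~$t$. We regard it as a window move with an empty window, in which only $i$ reaches~$i$.
\end{itemize}

Fix $\cH_t$ and the erasures of the window, which are independent of the inputs. Let $\xi_i$ consist of $y_i^t$ and the symbols that $i$ sends and receives in the window. A possible value of $\cH_{t+1}$ occurs exactly when each input $X_i$ is consistent with the corresponding~$\xi_i$. This means that $X_i$ has the stated label and that, given the stated received symbols, it makes $i$ send the stated sent symbols. This is a separate condition on each input. By induction we obtain the following \emph{rectangle property}:
\begin{quote}
The inputs are independent given any record. Moreover, once $\cH_t$ and the erasures are fixed, the law of $X_i$ given $\cH_{t+1}$ depends only on~$\xi_i$, and hence equals its law given~$\xi_i$.
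\end{quote}

The \emph{deficiency} of a random bit string~$Z$ of fixed length is $|Z|-H(Z)\ge0$. Given the value of~$\cH_t$, let $Z_i$ be the restriction of~$X_i$ to the subtree rooted at~$p_i^t$, and let $D_i^t$ be its deficiency under the conditional law. Our potential is
\[
\Phi_t=\sum_{i\in I}D_i^t .
\]
We have $\Phi_0=0$, and $\Phi_m=0$ because the subtrees at level~$m$ are empty.

Call player~$i$ \emph{biased} if, given~$\cH_t$, some value of $y_i^t$ has probability greater than~$3/4$. In that case
\begin{equation}\label{eq:biased}
D_i^t\ \ge\ 1-H(y_i^t)\ >\ 1/6 .
\end{equation}
Here and in the next two lemmas, all entropies and probabilities are conditioned on the value of~$\cH_t$.

\subparagraph*{Technical lemmas.}
We first show that a player cannot guess its key, and then that this makes the potential contract.

\begin{lemma}\label{lem:guess}
Fix a player~$i$ and the erasures of the window. Let $U$ be the tuple of inputs of the players that reach~$i$, and let $Y$ be as in Definition~\ref{def:shield}, with $B$ the set of biased players. Then $\Pr[z_i^t=s\mid U]\le(3/4)^Y$ for every $s\in\Gamma$. If $|B|\le M$ and the window is empty, then $(3/4)^Y\le\gamma$.
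\end{lemma}
\begin{proof}
In each of the $Y$ groups choose an unbiased player who does not reach~$i$. Condition on the inputs of all players that were not chosen, which include~$U$. The groups are disjoint, so the event $z_i^t=s$ prescribes the label of each chosen player. These $Y$ labels are independent, and each takes any given value with probability at most~$3/4$.

For an empty window, $Y$ is at least as large as for any erasure pattern of a full window. The last claim therefore follows from Definition~\ref{def:shield}.
\end{proof}

\begin{lemma}\label{lem:step}
Let $t<m$.
\begin{enumerate}
\item After a free move, $\E[\Phi_{t+1}]\le\Phi_t-\sum_{i\in I}(1-H(y_i^t))$.
\item If at most $M$ players are biased, then $\E[\Phi_{t+1}]\le\gamma\Phi_t$ after a free move, and $\E[\Phi_{t+1}]\le\gamma(\Phi_t+c)$ after a window move.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix $i$ and the erasures. Let $c_i=2W\deg(i)\log q$ for a window move and $c_i=0$ for a free move, so that $H(\xi_i)\le H(y_i^t)+c_i$.

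For $s\in\Gamma$, let $Z_{i,s}$ be the restriction of $X_i$ to the subtree rooted at $p_i^t\circ s$, and let $F_s(\xi_i)\ge0$ be its deficiency given the value of~$\xi_i$. By the rectangle property,
\[
D_i^{t+1}=F_{z_i^t}(\xi_i).
\]
The string $Z_i$ consists of the strings $Z_{i,s}$ and the bit $y_i^t$, and this bit is part of~$\xi_i$. By subadditivity of entropy,
\begin{equation}\label{eq:sum}
\sum_{s\in\Gamma}\E[F_s(\xi_i)]
\le |Z_i|-1-H(Z_i\mid\xi_i)
\le D_i^t-1+H(\xi_i)
\le D_i^t-(1-H(y_i^t))+c_i .
\end{equation}
Since $D_i^{t+1}\le\sum_sF_s(\xi_i)$, summing over~$i$ gives Item~1.

For Item~2, recall that $\xi_i$ is a function of the tuple~$U$ of Lemma~\ref{lem:guess}. That lemma and~\eqref{eq:sum} give
\[
\E[D_i^{t+1}]=\sum_{s\in\Gamma}\E\bigl[F_s(\xi_i)\Pr[z_i^t=s\mid U]\bigr]\le(3/4)^Y(D_i^t+c_i).
\]
The set of biased players and the number $D_i^t$ do not depend on the erasures of the new window. Averaging over these erasures and summing over~$i$ completes the proof.
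\end{proof}

It follows that a scheme needs almost one window for each level.

\begin{lemma}\label{lem:lower}
Let $\eta\in(0,1)$, and suppose a layout is $(W,M,\gamma)$-shielded with
\[
\gamma\le\min\Bigl\{\frac18,\ \frac{\eta M}{48c}\Bigr\}.
\]
Then every scheme that solves the pointer task of depth~$m$ with probability at least~$1/2$ has length greater than $W\lfloor(1-\eta)m\rfloor$.
\end{lemma}
\begin{proof}
Suppose not. Pad the scheme to $A=\lfloor(1-\eta)m\rfloor$ windows, and fix its randomness so that it succeeds with probability at least $1/2$ on uniform inputs. Call level $t<m$ \emph{fresh} if $\Phi_t\le M/6$. The observer makes a window move if the level is fresh and some window has not yet been uncovered. Otherwise it makes a free move.

At a fresh level at most $M$ players are biased, by~\eqref{eq:biased}. So Item~2 of Lemma~\ref{lem:step} gives $\E[\Phi_{t+1}\mid\cH_t]\le\Phi_t+\gamma c$.

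At a level that is not fresh, the move is free. If more than $M$ players are biased, then by Item~1 and~\eqref{eq:biased} the potential drops in expectation by at least $M/6$. Otherwise, by Item~2, it drops in expectation by at least $(1-\gamma)\Phi_t\ge M/12$.

Let $N$ be the number of levels that are not fresh. Summing over the levels,
\[
0=\E[\Phi_m-\Phi_0]\le\gamma cm-\frac{M}{12}\,\E[N].
\]
Hence $\E[N]\le\eta m/4$, and $\Pr[N\ge\eta m]\le1/4$.

If $N<\eta m$, there are more than $A$ fresh levels. Let $t$ be the $(A+1)$-st of them and condition on~$\cH_t$. This record contains the entire execution, so the output of a fixed player~$i$ is a function of $X_i$ alone. By Lemma~\ref{lem:guess} for an empty window, this output contains the correct key $z_i^t$ with probability at most~$\gamma$. The scheme therefore succeeds with probability at most $1/4+\gamma<1/2$, a contradiction.
\end{proof}

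\subsection{Networks of large girth}

It remains to find shielded layouts. Consider a rooted subtree of the network whose leaves are all at depth~$h$, and in which every vertex at height $j\in[h]$ has exactly $d_j\ge1$ children. We call it a \emph{$(d_1,\dots,d_h)$-tree}. Given integers $\tau_1,\dots,\tau_h\ge0$, split the first $\sum_j\tau_j$ timesteps into consecutive intervals $J_1,\dots,J_h$ of these lengths.

A leaf is \emph{late} if, for every~$j$, the $j$-th link on its path to the root is erased in the upward direction throughout~$J_j$. Suppose a walk along unerased transmissions, at increasing times, crosses these links in order. By induction on~$j$, it crosses the $j$-th link after time $\tau_1+\dots+\tau_j$.

\begin{lemma}\label{lem:late}
Suppose that for every $j$, either $\tau_j=0$ or $d_j\eps^{\tau_j}\ge2$. Then a late leaf exists with probability at least~$1/2$.
\end{lemma}
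\begin{proof}
We use induction on~$h$, the case $h=0$ being trivial. If $\tau_h=0$, apply the hypothesis to any child of the root. Otherwise, consider for each child the event that its subtree has a late leaf and that its link to the root is erased throughout~$J_h$. These events are independent, and each has probability at least $\eps^{\tau_h}/2$. They all fail with probability at most $\exp(-d_h\eps^{\tau_h}/2)\le1/e$.
\end{proof}

We use the following theorem of Erd\H{o}s and Sachs~\cite{ES63}: for all $\Delta,g\ge3$ there is a connected $\Delta$-regular graph of girth at least~$g$ with at most $4\Delta^g$ vertices.

\begin{theorem}\label{thm:lower}
For every $\delta\in(0,1)$ and every large enough~$\Delta$, there is a $\Delta$-regular network~$G$ with
\[
\sigma(G)\ge(1-\delta)^2\Bigl\lfloor(1-\delta)\frac{\log(\Delta-1)}{\lambda}\Bigr\rfloor .
\]
\end{theorem}
\begin{proof}
Let $\tau=\lfloor(1-\delta)\log(\Delta-1)/\lambda\rfloor$, $h=\lceil1/\delta\rceil$ and $W=h\tau$. Let $G$ be a $\Delta$-regular graph of girth greater than $2(W+h+1)$ with $n=2^{O(\log^2\Delta)}$ vertices, where the constant depends on~$\delta$.

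Take $I=V$ and $L=\Delta$. For a neighbor $u$ of~$i$, the group $S_{i,u}$ consists of the vertices at distance $h+1$ from~$i$ whose shortest path to~$i$ passes through~$u$. By the girth, these are the leaves of a $(\Delta-1,\dots,\Delta-1)$-tree of height~$h$ rooted at~$u$, and the trees of different neighbors are disjoint.

Without noise, a level takes $h+1$ rounds. In the first round every party sends its label to all its neighbors. In each later round, it sends to each neighbor the parity of the bits it received in the previous round from its other neighbors. The bit that $u$ sends to~$i$ in round $h+1$ is the parity of the labels in~$S_{i,u}$. So the pointer task has a noiseless protocol of length $(h+1)m$, in which each player's transcript determines its output.

We now check that the layout is shielded. For large~$\Delta$ we have $(\Delta-1)\eps^\tau\ge(\Delta-1)^\delta\ge2$. By Lemma~\ref{lem:late}, each of the $\Delta$ groups of~$i$ contains a late leaf with probability at least~$1/2$, independently of the others.

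A late leaf~$w$ does not reach~$i$. Indeed, a walk from $w$ to~$i$ within the window has at most $W$ links, so by the girth its union with the shortest path from $w$ to~$i$ is a tree. The walk must then cross the links of that path in order, and it crosses the $h$-th one after time~$W$.

Removing one player affects at most one group of~$i$. Hence the layout is $(W,1,\gamma)$-shielded with
\[
\gamma=\tfrac43\bigl(\tfrac12+\tfrac12\cdot\tfrac34\bigr)^\Delta=\tfrac43\bigl(\tfrac78\bigr)^\Delta .
\]
On the other hand, $c=2Wn\Delta\log q=2^{O(\log^2\Delta)}$. For large~$\Delta$, Lemma~\ref{lem:lower} therefore applies with $\eta=\delta$. Letting $m\to\infty$ gives $\sigma(G)\ge(1-\delta)W/(h+1)\ge(1-\delta)^2\tau$.
\end{proof}

Since $\delta$ is arbitrary, Theorem~\ref{thm:main} follows from Theorem~\ref{thm:upper}, Lemma~\ref{lem:binary} and Theorem~\ref{thm:lower}.

\begin{proof}[Proof of Corollary~\ref{cor:bsc}]
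Rajagopalan and Schulman~\cite{RS94} simulate any protocol of length~$T$ over this channel in $O_p(T\log(\Delta+1)+\log n)$ timesteps, with failure probability $2^{-\Omega(T)}$. This gives the upper bound.

For the lower bound, take the binary erasure channel with $\eps=2p$ and let the receiver replace every~$\bot$ by a fresh random bit. The result is a binary symmetric channel with crossover probability~$p$. So every scheme for the latter channel gives a scheme of the same length for the former, and Theorem~\ref{thm:lower} applies.
\end{proof}

\section{The slowdown of every tree}\label{sec:trees}

Throughout this section $G$ is a tree, $\beta=\beta_G$ and $\kappa=\kappa(G)$.

\subsection{The coding scheme}

Fix $k\ge1$ and split $\pi$ into \emph{epochs} of $k$ rounds, padding the last one if necessary. Consider an epoch and a directed link $u\to v$. Since $G$ is a tree, the parties on $u$'s side of the link are affected by the others only through the bits that $v$ sends to~$u$. For $j\in[k]$ we can therefore define a \emph{table}
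\[
f^j_{u\to v}\colon\{0,1\}^{j-1}\to\{0,1\}.
\]
Its value at~$x$ is the bit that $u$ would send to~$v$ in round~$j$ of the epoch, if the earlier epochs ran correctly and $v$ sent~$x$ to~$u$ in the first $j-1$ rounds of this epoch.

Suppose $u$ knows its transcript of the earlier epochs and the tables $f^{j'}_{w\to u}$ for all $j'<j$ and all neighbors $w\ne v$. Then it can compute $f^j_{u\to v}$. For each~$x$ it runs its part of~$\pi$ round by round. It takes $v$'s bits from~$x$, and it obtains each other neighbor's bits by evaluating that neighbor's tables on the bits sent to it so far in this run. In the same way, once $u$ has all $k$ tables from all its neighbors, it can compute its true transcript of the epoch.

The scheme runs one handshake for every directed link $u\to v$, with $\delta=1/2$. In it, $u$ sends its tables in order, bit by bit, as soon as it can compute them, and $v$ responds with zeros. The two handshakes of a link use alternate slots, which doubles the running time.

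\subsection{Analysis}

\begin{lemma}\label{lem:treeupper}
$\sigma(G)=O(\kappa)$.
\end{lemma}
\begin{proof}
All accepted tables are correct, by Item~1 of Definition~\ref{def:hs} and induction on time. We specify predecessors for whole tables. The first exchange of a table has the last exchanges of these tables as its predecessors, and every other exchange has only the exchange before it.

For $j\ge2$, the predecessors of $f^j_{u\to v}$ are $f^{j-1}_{u\to v}$ and the tables $f^{j-1}_{w\to u}$ with $w\ne v$. The predecessors of $f^1_{u\to v}$ are $f^k_{u\to v}$ and all the tables $f^k_{w\to u}$ of the previous epoch, if there is one. As explained above, a table can be computed once its predecessors have been delivered.

Trace a chain backwards through one epoch, starting at $f^k_{u\to v}$. In each of $k-1$ steps it either stays on its link or moves one link further away from~$v$. Since $G$ is a tree, this part of the chain is determined by the set of steps in which it moves and by the sender~$u'$ of the table at which it ends. This gives at most $2^k\beta(k)$ possibilities. The step into the previous epoch has at most $\deg(u')+1\le\beta(k)$ possibilities.

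So there are at most $2n(2^k\beta(k)^2)^{\lceil T/k\rceil}$ chains, each with at most $2^k\lceil T/k\rceil$ exchanges. By Lemma~\ref{lem:chain},
\[
O\bigl(\lceil T/k\rceil(2^k+\log\beta(k))+\log n\bigr)
\]
timesteps suffice, except with probability $2^{-T}$. Choose the best~$k$.
\end{proof}

For the lower bound we need late leaves in trees that are not regular, and we need them with high probability.

\begin{lemma}[Analog of Lemma~\ref{lem:late}]\label{lem:late2}
Let $x>0$ and $h\ge1$, and let $A_0$ be a set of at least $2^{h+8x}$ vertices at distance exactly~$h$ from a vertex~$i$. If $W\le(x-h)/\lambda-h$, then the probability that all the vertices of~$A_0$ reach~$i$ in a window of $W$ timesteps is at most $\exp(-2^{x-1})$.
\end{lemma}
\begin{proof}
Root $G$ at~$i$. We first extract a regular subtree by defining sets $A_1,\dots,A_h$. Given $A_{j-1}$, let $n_d$ be the number of vertices with at least $d$ children in~$A_{j-1}$. Since $\sum_{d\ge1}n_d=|A_{j-1}|$ and $\sum_{d\ge1}1/(2d^2)<1$, some $d_j\ge1$ satisfies $n_{d_j}\ge|A_{j-1}|/(2d_j^2)$. Let $A_j$ be the set of these $n_{d_j}$ vertices.

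Then $A_h=\{i\}$. Descending from~$i$, we find a $(d_1,\dots,d_h)$-tree whose leaves lie in~$A_0$. Its number of leaves $P=d_1\cdots d_h$ satisfies $1\ge|A_0|/(2^hP^2)$, so $P\ge2^{4x}$.

Let $g$ be the least index with $d_1\cdots d_g\ge\sqrt P$. The subtree has $Q=d_g\cdots d_h\ge\sqrt P$ vertices at height $g-1$. For $j\le g$ put
\[
\tau_j=\max\Bigl\{0,\Bigl\lfloor\frac{\log(d_j/4)}{2\lambda}\Bigr\rfloor\Bigr\}.
\]
These numbers satisfy the condition of Lemma~\ref{lem:late}, as well as $\eps^{\tau_j}\ge d_j^{-1/2}$ and
\[
\sum_{j\le g}\tau_j\ge\frac{\log\sqrt P-2h}{2\lambda}-h\ge W .
\]

For each of the $Q$ vertices at height $g-1$, consider the event that its subtree has a late leaf and that its upward link is erased throughout~$J_g$. These events are independent, and each has probability at least $\frac12d_g^{-1/2}\ge\frac12Q^{-1/2}$. If one of them occurs, the corresponding leaf does not reach~$i$ within $W$ timesteps. They all fail with probability at most $\exp(-\sqrt Q/2)\le\exp(-2^{x-1})$.
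\end{proof}

\begin{theorem}\label{thm:trees}
Every tree $G$ satisfies $\sigma(G)=\Theta(\kappa(G))$, with constants that depend only on $\eps$ and~$q$.
\end{theorem}
\begin{proof}
The upper bound is Lemma~\ref{lem:treeupper}. For the lower bound, first let a leaf receive $T$ uniform bits from its neighbor. Once the erasures and the randomness are fixed, a scheme of length~$R$ gives the leaf at most $q^R$ possible views. Hence $\sigma(G)\ge1/\log q$. We may therefore assume that $\kappa$ exceeds a large constant, and the estimates below use this.

Let $k=\lfloor\log\kappa\rfloor$. The definition of~$\kappa$ gives $\log\beta(k)\ge\kappa k-2^k\ge\kappa k/2$. So for some vertex~$v$ and some $k'\le k$, at least $2^{\kappa k/2}/(k+1)$ vertices lie at distance exactly~$k'$ from~$v$. Put
\[
L=10k,\qquad M=\lceil2^{\kappa k/3}\rceil,\qquad W=\Bigl\lfloor\frac{\kappa k}{64\lambda}\Bigr\rfloor .
\]
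Among those vertices choose disjoint sets $S_1,\dots,S_L$ of size $2M$ each. Let $I$ be their union, and let $S_{i,j}=S_j$ for every $i\in I$. Without noise, the $L$ parities can be collected at~$v$ and sent back to the players, with pipelining, in at most $2(k+L)=22k$ rounds per level.

The parties at distance greater than~$k'$ from~$v$ have no inputs. Each can be simulated, together with the noise on its links, by its ancestor at distance~$k'$. We may therefore delete them. Now every player is a leaf, and $c=4WLM\log q$.

Fix $i\in I$, a set $B$ of at most $M$ players, and $j\in[L]$. The set $S_j\setminus(B\cup\{i\})$ has at least $M-1$ vertices, all within distance~$2k$ of~$i$. At least $(M-1)/(2k)\ge2^{2k+\kappa k/4}$ of them lie at the same distance $h\le2k$ from~$i$. Apply Lemma~\ref{lem:late2} with $x=\kappa k/32$, and take a union bound over~$j$. This shows that the layout is $(W,M,\gamma)$-shielded with
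\[
\gamma=(3/4)^{L}+L\exp(-2^{x-1})\le2\cdot16^{-k}=O(\kappa^{-4}).
\]
Since $M/c=\Omega(1/(\kappa k^2))$, Lemma~\ref{lem:lower} applies with $\eta=1/2$. Letting $m\to\infty$ gives $\sigma(G)\ge W/(44k)=\Omega(\kappa)$.
\end{proof}

\end{document}
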